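# Hiding Gaps in Martingales and Optimally Fair Multi-Party Coin-Tossing: Constructions & Hardness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose $n$ parties toss a coin in $r$ rounds, and all but one of them may cheat or abort. Cleve (1986) showed that an efficient adversary can always bias the outcome by $\Omega(1/r)$. A matching protocol was known only for $n=2$. The best known bias was $O(\sqrt{\log r}/r)$ for three parties and roughly $r^{-2/3}$ for four, with the exponent tending to $-1/2$ as $n$ grows.

Assuming oblivious transfer, we construct an $n$-party $r$-round protocol with bias $O(4^n/r)$. Thus Cleve's bound is tight for every constant number of parties. The construction rests on a Gaussian martingale with two properties. Its gaps are hard to predict from the adversary's view, and the parties who survive an abort can continue it without knowing its current value.

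We also prove that an exponential dependence on $n$ is necessary. For $n\ge C\log r$, every protocol admits an efficient fail-stop attack with bias $\Omega(r^{-1/2})\cdot 2^{-O(\log^2 r/n)}$. In particular, the information-theoretic bound $\Omega(1/\sqrt r)$ is achieved by efficient attacks once there are $\Omega(\log^2 r)$ parties. Previously, coming within polylogarithmic factors of this bound required $r^{\Omega(1)}$ parties.

**Keywords:** Discrete-time Martingale, Multi-party Coin-tossing, Fair Computation, Fail-stop Attacks

## 1 Introduction

**The Motivating Problem.** A group of $n$ parties wants to generate a common random bit in $r$ rounds. An adversary controls up to $n-1$ of them, and the honest parties must output a common bit even if all the others walk away. A protocol is *$\varepsilon$-unfair* if no efficient adversary can change the probability of heads by more than $\varepsilon$. How small can $\varepsilon$ be?

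*The Known Protocols.* The majority protocol is $O(n/\sqrt r)$-unfair [ABCGM85, Cle86], and every protocol has unfairness $\Omega(1/r)$ [Cle86]. Moran, Naor, and Segev [MNS09] matched the lower bound for two parties. Buchbinder, Haitner, Levi, and Tsfadia [BHLT17] call the case $n>2$ the main open question of the area. Their protocol has unfairness roughly $r^{-2/3}$ for four parties and $r^{-4/7}$ for five.

*The New Protocol.* We achieve unfairness $O(1/r)$ for every constant $n$.

**The Martingale Framework.** Let $X_i$ be the probability of heads given the information released in the first $i$ of $m$ steps. This martingale ends in $\{0,1\}$, so it must have large gaps [CI93]. Khorasgani, Maji, and Mukherjee [KMM19] determined the least possible expected gap, and showed that some stopping time $\tau$ always satisfies
$$\mathbb E\,|X_\tau-X_{\tau-1}|\ \ge\ \frac{2}{\sqrt{2m-1}}\,X_0(1-X_0).$$
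Hence an adversary who sees $X_i$, and can then undo step $i$ by aborting, gains $\Omega(1/\sqrt m)$.

Cryptography can hide $X_i$, but only in part. Each set $U$ of parties needs a *defense*: data from which it can finish the protocol alone, with expected outcome $X_i$. The adversary reads the defense of every fully corrupted set.

**The Problem Statement.** We need defenses that meet two conflicting requirements. They must be noisy, so that they reveal little about the current gap. The survivors must also be able to open their noisy defense *fairly*. Otherwise a second abort lets the adversary inspect the noise and reject it. The protocol of [BHLT17] trades one requirement against the other, and loses in the exponent of $r$ with each additional party. We meet both at once.

### 1.1 Our Contributions

Throughout, $C$ denotes a sufficiently large absolute constant.

**Theorem 1 (Construction).** *Assume that constant-round oblivious transfer exists. For all $n\ge2$ and $r\ge1$ that are polynomially bounded in the security parameter, there is an efficient $n$-party $r$-round coin-tossing protocol that is $C4^n/r$-unfair against malicious adversaries corrupting up to $n-1$ parties.*

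The theorem uses the same secure-computation compiler as the earlier protocols (see Section 2). The rest of the analysis is information-theoretic. Its core is Theorem 4: an $m$-step martingale in which an observer of $K$ defenses per step can gain only $O(K^2/m)$ by stopping.

**Theorem 2 (Hardness).** *Let $r\ge2$ and $n\ge C\log r$. Every $n$-party $r$-round coin-tossing protocol has an efficient fail-stop adversary that corrupts $n-1$ parties and changes the probability of heads by at least*
$$\frac1{C\sqrt r}\cdot 2^{-C\log^2 r/n}.$$

Together, the theorems determine the order of growth of the logarithm of the best constant in Cleve's bound.

**Corollary 3.** *Let $\mathrm{opt}(n)$ be the infimum of all $a$ such that, for every $r$, there is an $n$-party $r$-round protocol that is $a/r$-unfair. Under the assumption of Theorem 1, $\mathrm{opt}(n)=2^{\Theta(n)}$ as $n\to\infty$.*

**Remark (The threshold in the number of parties).** For $n\le(\frac14-\Omega(1))\log r$, Theorem 1 beats $1/\sqrt r$ by a power of $r$. For $n=\omega(\log r)$, Theorem 2 rules out such an improvement. For $n=\Omega(\log^2r)$, it gives the bound $\Omega(1/\sqrt r)$.

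**Remark (What remains open).** We do not determine the base of the exponential in Corollary 3. For large $n$, a factor of $n$ still separates Theorem 2 from the majority protocol.

### 1.2 Prior Approaches to Multi-Party Fair Coin-Tossing

| Work | Parties | Corruptions | Unfairness |
|---|---|---|---|
| [ABCGM85, Cle86] | any $n$ | $n-1$ | $O(n/\sqrt r)$ |
| [MNS09] | $2$ | $1$ | $O(1/r)$ |
| [BOO10] | constant | $<2n/3$ | $O(1/r)$ |
| [HT17] | $3$ | $2$ | $O(\log^3r/r)$ |
| [AO16] | constant | $<3n/4$ | $O(\log^3r/r)$ |
| [BHLT17] | $n\le\frac12\log\log r$ | $n-1$ | $O\big(n^42^n\sqrt{\log r}\,/\,r^{1/2+1/(2^{n-1}-2)}\big)$ |
| Theorem 1 | any $n$ | $n-1$ | $O(4^n/r)$ |

All rows but the first use oblivious transfer. Black-box use of one-way functions cannot beat $1/\sqrt r$ [MW20].

Our construction inherits secret-shared defenses for subsets from [BOO10]. From Haitner and Tsfadia [HT17] it takes a slowly moving martingale with unequal steps, and the idea of reusing randomness across rounds to limit leakage. Giving the survivors a noisy version of the martingale is from [BHLT17]. The Gaussian observation process is the one underlying stochastic localization [Eld13], and turning a prior Gaussian sample into a posterior one is a known device in statistics (see [PY10]). The new steps are to use this device to make the recursion over aborts exact, and to design masks that remove the remaining logarithmic loss.

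On the hardness side, Beimel, Haitner, Makriyannis, and Omri [BHMO18] obtain bias roughly $1/(\sqrt r\log^k r)$ when $n^k\ge r$. For $n\le\log^2r$, this does not improve on Cleve's bound. We follow them in averaging the defenses of many subsets, in using a sum-of-squares argument, and in stopping by a differentially private rule. Our stopping rule also draws on [NRS07, DL09]. The main new tool is an averaging lemma (Lemma 12) whose error does not accumulate with the size of the subsets.

## 2 Preliminaries

We write $\log$ for the base-2 logarithm and $[n]=\{1,\dots,n\}$. The value of $C$ may change from line to line. The standard Gaussian density and distribution function are $\varphi$ and $\Phi$. The Euclidean norm of a vector is $|\cdot|$.

**Gaussian Facts.** For $f\colon\mathbb R\to\mathbb R$, let $\|f\|^2=\mathbb E f(\xi)^2$, where $\xi\sim N(0,1)$. Let $f^{\rm ev}$ and $f^{\rm od}$ be the even and odd parts of $f$. Even functions are orthogonal to odd ones. We use two standard consequences of the Hermite expansion [O'D14, Chapter 11].

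* **(G1)** The Poincaré inequality: $\operatorname{Var}f(\xi)\le\|f'\|^2$.
* **(G2)** Let $z,\xi$ be jointly standard Gaussian with correlation $\kappa\in[0,1]$. Let $F(z)$ have variance $\sigma^2$, and put $f(\xi)=\mathbb E[F(z)\mid\xi]-\mathbb EF(z)$. Conditioning multiplies the degree-$k$ Hermite coefficient by $\kappa^k$. Hence $\|f\|\le\kappa\sigma$ and $\|f^{\rm ev}\|\le\kappa^2\sigma$.

**Protocols and Adversaries.** The parties have independent random tapes and communicate in synchronous rounds, with a broadcast channel. The adversary is static, non-uniform, and polynomial-time in the security parameter $\lambda$. It is *rushing*: it receives the honest messages of a round before sending its own. A *fail-stop* adversary follows the protocol, except that it may silence corrupted parties.

In a *coin-tossing protocol*, the honest parties always output a common bit, and this bit is uniform if everyone is honest. These requirements, and all bounds on unfairness, are up to terms negligible in $\lambda$. We suppress such terms.

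**Secure Computation with Identifiable Abort.** In an ideal call with identifiable abort, the adversary first receives the outputs of the corrupted parties. It then either lets all honest parties receive their outputs, or names a corrupted party. In the second case, all honest parties receive only that name.

As in the earlier protocols, we use the following fact [Pas04, BOO10]; see also [BHLT17, Section 1.2]. Given constant-round oblivious transfer, every efficient functionality can be securely computed with identifiable abort in a constant number of rounds, against any number of corruptions. Such calls compose sequentially [Can00]. A compiler using $\mathrm{poly}(n)$ rounds would only multiply the bound of Theorem 1 by $\mathrm{poly}(n)$.

## 3 Hiding Gaps in Martingales: A Gaussian Approach

Fix integers $m,K\ge1$ and a real number $c$. Define
$$t_i=\Big(\frac{i}{m+1-i}\Big)^{16}\quad(0\le i\le m),\qquad d_i=t_i-t_{i-1}\quad(1\le i\le m).$$
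The following process gradually releases a secret $x\sim N(c,1)$. Running it requires $x$, but not $c$.

> **The release process.** Put $Y_0=0$. For $i=1,\dots,m$, draw a fresh $g_i\sim N(0,1)$ and put
> $$Y_i=Y_{i-1}+d_ix+\sqrt{d_i}\,g_i,\qquad \Delta_i=(Y_i-Y_{i-1})/\sqrt{t_i}.$$
> A *channel* $v$ draws $R_v\sim|N(0,1)|$ once. In step $i$, it outputs $\eta_{v,i}=\mathsf{Mask}(R_v,\Delta_i)$, using fresh coins.
>
> **The sampler $\mathsf{Mask}(R,\Delta)$.**
> 1. Draw $y\sim N(\Delta,1)$.
> 2. With probability $1/\cosh(\Delta y)$, set $\rho=R$. Otherwise, set $\rho=|y|$.
> 3. Output $+\rho$ with probability $(1+\tanh(\Delta\rho))/2$, and $-\rho$ otherwise.

Claim 7 will show that, to anyone who does not know $R_v$, a single mask $\eta_{v,i}$ is exactly $N(\Delta_i,1)$. In most steps, however, only its sign is fresh. This prevents an observer from waiting for an unusually large, and hence unusually informative, sample.

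**The Filtrations.** An observer watches $K$ channels. Let $R=(R_1,\dots,R_K)$, and let $\mathcal G_i$ be generated by $R$ and by all $Y_l$ and $\eta_{v,l}$ with $l\le i$ and $v\in[K]$. Define
$$\mathcal H_i=\mathcal G_{i-1}\vee\sigma(\eta_{1,i},\dots,\eta_{K,i})\quad(1\le i\le m),\qquad \mathcal H_{m+1}=\mathcal G_{m+1}=\mathcal G_m\vee\sigma(x).$$
So in step $i$ the observer knows the entire past and the current masks, but not $Y_i$.

Let $X_i=\Pr[x\ge0\mid\mathcal G_i]$. The masks depend on $x$ only through the $Y_l$. By Bayes' rule, for $i\le m$ the law of $x$ given $\mathcal G_i$ is $N\big(\frac{c+Y_i}{1+t_i},\frac1{1+t_i}\big)$. Therefore
$$X_i=\Phi(c_i),\quad\text{where}\quad c_i=\frac{c+Y_i}{\sqrt{1+t_i}},\qquad\text{and}\qquad X_{m+1}=\mathbf 1_{x\ge0}.$$

**Theorem 4.** *For every $c$, and every stopping time $\tau\in\{1,\dots,m+1,\infty\}$ of the filtration $(\mathcal H_i)$,*
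$$\big|\mathbb E[(X_\tau-X_{\tau-1})\mathbf 1_{\tau<\infty}]\big|\le CK^2/m.$$

Intuitively, a typical gap has size $m^{-1/2}$, and a mask has correlation about $m^{-1/2}$ with it. The observer gains the product of the two.

**Coordinates for One Step.** For $1\le i\le m$, define positive numbers $\kappa_i,\mu_i$ by
$$\kappa_i^2=\frac{d_i}{1+t_i},\qquad \mu_i^2=\frac{d_i}{t_i}\cdot\frac{1+t_i}{1+t_{i-1}}.$$
Note that $\kappa_i<1$ and $\kappa_i\le\mu_i$. Given $\mathcal G_{i-1}$, write $x=(c_{i-1}+z)/\sqrt{1+t_{i-1}}$ and $\xi=\kappa_iz+\sqrt{1-\kappa_i^2}\,g_i$. Then $z$ and $\xi$ are standard Gaussians with correlation $\kappa_i$. Substituting into the definitions gives
$$\Delta_i=\mu_i(\kappa_ic_{i-1}+\xi),\qquad c_i=\frac{c_{i-1}+\kappa_i\xi}{\sqrt{1-\kappa_i^2}}.\tag{1}$$

**Lemma 5.** *Let $1\le i\le m$ and $B\in\mathcal H_i$. Put $\pi=\Pr[B\mid\mathcal G_{i-1}]$ and $S=\sqrt K+|R|$. Then*
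$$\big|\mathbb E[\mathbf 1_B(X_i-X_{i-1})\mid\mathcal G_{i-1}]\big|\le C\,\kappa_i\mu_i\,e^{-c_{i-1}^2/8}\,\big(S^2\pi+S^4\mu_i^2\big).$$

### 3.1 Proof of Theorem 4

Let $M_i=\sqrt{1+t_i}\,e^{-c_i^2/2}$. By (1) and a Gaussian integral,
$$\mathbb E\big[e^{-c_i^2/2}\mid\mathcal G_{i-1}\big]=\sqrt{1-\kappa_i^2}\;e^{-c_{i-1}^2/2}.$$
Since $1-\kappa_i^2=(1+t_{i-1})/(1+t_i)$, the sequence $(M_i)_{i\le m}$ is a nonnegative martingale with $M_0\le1$. Its maximum $M^*$ satisfies $\Pr[M^*>y]\le1/y$, so $\mathbb E(M^*)^{1/4}\le4/3$.

Apply Lemma 5 to $B=\{\tau=i\}$, and substitute $e^{-c_{i-1}^2/8}=M_{i-1}^{1/4}(1+t_{i-1})^{-1/8}$. By Claim 6 below, for $i\le m$,
$$\big|\mathbb E[\mathbf 1_{\tau=i}(X_i-X_{i-1})]\big|\le C\,\mathbb E\Big[M_{i-1}^{1/4}\Big(\frac{S^2\mathbf 1_{\tau=i}}m+\frac{S^4}{m^2}\Big)\Big].$$
Since $S\ge1$, the sum over $i\le m$ is at most $\frac Cm\mathbb E[(M^*)^{1/4}S^4]$. The variables $M^*$ and $S$ are independent, and $\mathbb ES^4\le8(K^2+\mathbb E|R|^4)\le32K^2$. So the sum is at most $CK^2/m$.

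The last step contributes at most
$$\mathbb E|X_{m+1}-X_m|=2\,\mathbb E[X_m(1-X_m)]\le2\,\mathbb Ee^{-c_m^2/2}\le2(1+t_m)^{-1/2}\le2m^{-8}.\qquad\blacksquare$$

**Claim 6.** *Let $1\le i\le m$ and $j=\min\{i,m+1-i\}$. Then*
$$\mu_i^2\le C/j\qquad\text{and}\qquad\kappa_i\mu_i(1+t_{i-1})^{-1/8}\le Cj/m^2.$$

*Proof.* We have
$$\frac{t_{i-1}}{t_i}=\Big(1-\frac1i\Big)^{16}\Big(1-\frac1{m+2-i}\Big)^{16}\ge1-\frac{32}j,$$
so $d_i/t_i\le32/j$. For $i\ge2$ this ratio is also at least $4^{-16}$, and $t_1\le1$. Hence $1+t_i\le C(1+t_{i-1})$ for all $i$.

It follows that $\mu_i^2\le C/j$ and $\kappa_i^2\le(32/j)\min\{1,t_i\}$. Therefore
$$\kappa_i\mu_i(1+t_{i-1})^{-1/8}\le\frac Cj\min\{t_i,1/t_i\}^{1/8}=\frac Cj\Big(\frac j{m+1-j}\Big)^2\le\frac{4Cj}{m^2}.\qquad\blacksquare$$

### 3.2 Estimation of One Step: Proof of Lemma 5

We first describe the distribution of a mask.

**Claim 7.**

1. *For fixed $R$ and $\Delta$, the magnitude $\rho$ in $\mathsf{Mask}(R,\Delta)$ can equivalently be sampled as follows. Draw $J\sim\mathrm{Poisson}(\Delta^2/2)$. If $J=0$, set $\rho=R$. Otherwise, draw $\rho^2$ from the chi-square law with $2J+1$ degrees of freedom.*
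2. *For fixed $\Delta$ and $R\sim|N(0,1)|$, the output of $\mathsf{Mask}(R,\Delta)$ is $N(\Delta,1)$.*

*Proof.* For $y\sim N(\Delta,1)$, the density of $|y|$ at $\rho>0$ is
$$2\varphi(\rho)e^{-\Delta^2/2}\cosh(\Delta\rho)=\sum_{k\ge0}e^{-\Delta^2/2}\frac{(\Delta^2/2)^k}{k!}\cdot\frac{2\rho^{2k}\varphi(\rho)}{(2k-1)!!},$$
where $(-1)!!=1$. The last fraction is the density of the square root of a chi-square variable with $2k+1$ degrees of freedom. Step 2 of the sampler removes exactly the term $k=0$ and places its mass at $R$. This proves part 1.

If $R\sim|N(0,1)|$, this replacement does not change the law, so $\rho$ is distributed as $|y|$. Step 3 samples the conditional law of the sign of $y$ given $|y|=\rho$. This proves part 2. $\blacksquare$

Now condition on $\mathcal G_{i-1}$, and abbreviate $\gamma=c_{i-1}$, $\kappa=\kappa_i$, and $\mu=\mu_i$. The event $B$ is then determined by the $K$ current masks.

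Since $x\ge0$ is equivalent to $z\ge-\gamma$, we have $X_i-X_{i-1}=f(\xi)$, where $f(\xi)=\Pr[z\ge-\gamma\mid\xi]-\Phi(\gamma)$. By (G2) and the bound $\Phi(\gamma)(1-\Phi(\gamma))\le e^{-\gamma^2/2}$,
$$\mathbb Ef=0,\qquad\|f\|\le\kappa e^{-\gamma^2/4},\qquad\|f^{\rm ev}\|\le\kappa^2e^{-\gamma^2/4}.\tag2$$
Let $a(\xi)=\Pr[B\mid\xi]$. Then $\mathbb Ea=\pi$, and our task is to bound $|\mathbb E[af]|$.

Let $b(\rho,\Delta)$ be the probability of $B$ when the masks have magnitudes $\rho=(\rho_1,\dots,\rho_K)$ and their signs $s_v$ are drawn with parameter $\Delta$. Differentiating the product law of the signs gives
$$\partial_\Delta b=\mathbb E[\mathbf 1_BW],\qquad W=\sum_v\rho_v\big(s_v-\tanh(\Delta\rho_v)\big).$$
We have $|W|\le2\sqrt K|\rho|$. The summands of $W$ are independent with mean zero, so $\mathbb EW^2\le|\rho|^2$. Consequently,
$$|\partial_\Delta b|\le2\sqrt K\,|\rho|\,b\qquad\text{and}\qquad|\partial_\Delta b|\le|\rho|\sqrt b.\tag3$$

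Split $a=a_0+a_1$, where $a_0(\xi)=b(R,\mu(\kappa\gamma+\xi))$ corresponds to reusing all the magnitudes.

**The Reused Magnitudes.** Let $\pi_0$ and $\sigma_0$ be the mean and standard deviation of $a_0(\xi)$. Note that $2\sqrt K|R|\le S^2$. By (G1) and the two bounds in (3),
$$\sigma_0\le\mu S^2\|a_0\|\le\mu S^2(\pi_0+\sigma_0),\qquad\sigma_0\le\mu S\sqrt{\pi_0}\le\pi_0+\mu^2S^2.$$
Substituting the second bound into the right side of the first yields
$$\sigma_0\le2\mu S^2(\pi_0+\mu^2S^2).\tag4$$

**The Fresh Magnitudes.** Use the description in Claim 7, with counts $J_1,\dots,J_K$. Their sum is Poisson with mean $K\Delta^2/2$. Given that the sum equals $k$, the law of $\rho$ does not depend on $\Delta$, and $\mathbb E|\rho|^2\le|R|^2+3k$.

Let $b_k(\Delta)\in[0,1]$ be the mean of $b(\rho,\Delta)$ under this law. By (3), $|b_k'|\le S+2k$. Hence $|b_k'-b_0'|\le4Sk$. For $u\ge0$, define
$$F(u,\Delta)=\sum_{k\ge0}e^{-u}\frac{u^k}{k!}\big(b_k(\Delta)-b_0(\Delta)\big).$$
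Then $a_1(\xi)=F(K\Delta^2/2,\Delta)$ at $\Delta=\mu(\kappa\gamma+\xi)$. Moreover,
$$|F|\le u,\qquad|\partial_\Delta F|\le4Su,\qquad|\partial_uF|=\Big|\sum_ke^{-u}\frac{u^k}{k!}(b_{k+1}-b_k)\Big|\le1.$$

At both $\xi$ and $-\xi$, the value $u=K\Delta^2/2$ is at most $K\mu^2(|\gamma|+|\xi|)^2/2$. Replacing $\xi$ by $-\xi$ changes $u$ by $2K\mu^2\kappa|\gamma\xi|$ and changes $\Delta$ by $2\mu|\xi|$. Therefore
$$|a_1(\xi)-a_1(-\xi)|\le2K\mu^2\kappa|\gamma\xi|+4SK\mu^3|\xi|(|\gamma|+|\xi|)^2.$$
Using $\kappa\le\mu$ and $1\le K\le S^2$, we obtain
$$\|a_1\|\le C(1+\gamma^2)S^2\mu^2,\qquad\|a_1^{\rm od}\|\le C(1+\gamma^2)S^3\mu^3.\tag5$$

**Conclusion.** By orthogonality and the Cauchy–Schwarz inequality,
$$|\mathbb E[af]|\le\sigma_0\|f\|+\|a_1^{\rm od}\|\,\|f\|+\|a_1\|\,\|f^{\rm ev}\|.$$
Insert (2), (4), and (5), and use $\pi_0\le\pi+\|a_1\|$ and $\kappa\le\mu$. This gives
$$|\mathbb E[af]|\le C\kappa\mu\,(1+\gamma^2)e^{-\gamma^2/4}\,(S^2\pi+S^4\mu^2).$$
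Finally, $(1+\gamma^2)e^{-\gamma^2/4}\le Ce^{-\gamma^2/8}$. $\blacksquare$

## 4 Applications to Coin-Tossing

### 4.1 An Optimally Fair Protocol: Proof of Theorem 1

We first describe the protocol with a trusted dealer who computes with real numbers. Appendix A removes the real numbers and the dealer.

Let $A$ be the set of active parties. Every nonempty $U\subseteq A$ has a defense $x_U\in\mathbb R$, shared so that only all of $U$ together can read it. Fix an honest party $h$.

In each step, the dealer shows the adversary the new defenses of all sets $U\not\ni h$, and any value addressed to everyone. The adversary may then *abort* the step by naming a party $p\in A\setminus\{h\}$. In that case the new values are discarded and $p$ leaves $A$. Here the adversary may be computationally unbounded, and we may take it to be deterministic.

> **Setup.** Start with $A=[n]$. The dealer shares independent values $x_U\sim N(0,1)$ for all nonempty $U\subseteq A$. If this step is aborted, repeat it with the smaller set $A$. Then run $\mathsf{Toss}(A,(x_U))$.
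>
> **$\mathsf{Toss}(A,(x_U))$.** If $|A|=1$, output $\mathbf 1_{x_A\ge0}$. Otherwise, the dealer runs the release process with secret $x_A$ and $m=m_{|A|}$ steps, with one channel for each nonempty $U\subsetneq A$. Put $x_{U,0}=x_U$.
>
> 1. In step $i=1,\dots,m$, the dealer shares among each nonempty $U\subsetneq A$ the defense
> $$x_{U,i}=\frac{x_U+Y_{i-1}+\sqrt{t_i}\,\eta_{U,i}}{\sqrt{1+t_i}}.\tag6$$
> 2. In step $m+1$, the dealer sends everyone the outcome $\mathbf 1_{x_A\ge0}$.
> 3. If $p$ aborts step $i$, the others run $\mathsf{Toss}\big(A\setminus\{p\},(x_{U,i-1})_{U\subseteq A\setminus\{p\}}\big)$.

The lengths $m_2,\dots,m_n$ are chosen below. Call the input of $\mathsf{Toss}$ *$c$-centered* if the values $x_U$ with $h\notin U$ are fixed numbers, and the values $x_U$ with $h\in U$ are independent $N(c,1)$ variables. The protocol never uses $c$.

**Lemma 8.** *On a $c$-centered input, against any adversary, the probability that $\mathsf{Toss}$ outputs $1$ differs from $\Phi(c)$ by at most*
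$$\varepsilon_{|A|}:=C\sum_{k=2}^{|A|}\frac{4^k}{m_k}.$$

*Proof.* We use induction on $|A|$.

**Base Case.** If $A=\{h\}$, the output is $1$ with probability exactly $\Phi(c)$.

**Inductive Step.** For the analysis, let the release process run to its end even after an abort. Use the notation of Section 3, with $x=x_A$. The observed channels are the $K=2^{|A|-1}-1$ nonempty sets that avoid $h$.

By (6), the adversary's view in step $i$ is $\mathcal H_i$-measurable. So the step $\tau$ of its first abort is a stopping time of $(\mathcal H_i)$. The time $\tau$, the named party, and the adversary's view up to that time are all determined by $\mathcal H_{m+1}$.

Condition on $\mathcal H_{m+1}$, and suppose $\tau<\infty$. By Claim 9 below, the input of the recursive call is $c_{\tau-1}$-centered. By induction, that call outputs $1$ with probability within $\varepsilon_{|A|-1}$ of $\Phi(c_{\tau-1})=X_{\tau-1}$. Thus the overall probability of output $1$ is within $\varepsilon_{|A|-1}$ of
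$$\mathbb E\big[X_{\tau-1}\mathbf 1_{\tau<\infty}+X_{m+1}\mathbf 1_{\tau=\infty}\big]=\Phi(c)-\mathbb E\big[(X_\tau-X_{\tau-1})\mathbf 1_{\tau<\infty}\big].$$
The equality is optional stopping, which applies because $\mathcal H_i\subseteq\mathcal G_i$. Theorem 4 bounds the last term by $C4^{|A|}/m_{|A|}$ in absolute value. $\blacksquare$

The next claim is the reason that the recursion loses nothing.

**Claim 9.** *Let the input be $c$-centered, and fix $0\le i\le m$. Given $\mathcal H_{m+1}$, the defenses $x_{U,i}$ with $h\in U\subsetneq A$ are independent $N(c_i,1)$ variables.*

*Proof.* For these sets $U$, the values $x_U$, the magnitudes $R_U$, and the coins of the channels are mutually independent, and independent of $\mathcal H_{m+1}$. This settles the case $i=0$.

For $i\ge1$, the conditioning fixes $Y_{i-1}$ and $\Delta_i$. By Claim 7, $Y_{i-1}+\sqrt{t_i}\,\eta_{U,i}$ is $N(Y_i,t_i)$, independently for different $U$. Adding $x_U\sim N(c,1)$ and dividing by $\sqrt{1+t_i}$ gives $N(c_i,1)$. $\blacksquare$

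**Choice of Parameters.** If $r\le C4^n$, let the first party broadcast a random bit, with default value $0$. This protocol is $1/2$-unfair, which suffices.

Otherwise, put $m_k=\lceil2^{k-n}\bar m\rceil$ for an integer $\bar m$. During the setup, the adversary's decisions are independent of the defenses of sets containing $h$. So, given its view, the first input to $\mathsf{Toss}$ is $0$-centered. By Lemma 8, the unfairness is at most
$$C\sum_{k\le n}\frac{4^k2^{n-k}}{\bar m}\le\frac{2C\,4^n}{\bar m}.$$

Every execution has at most $n+\sum_{k=2}^n(m_k+1)\le2\bar m+3n$ steps. Appendix A implements each step in a constant number of rounds, with negligible total error. We may therefore take $\bar m=\Theta(r)$. $\blacksquare$

### 4.2 Fail-stop Attacks: Proof of Theorem 2

Fix a protocol. Let $\varepsilon$ be the largest bias achieved by the efficient fail-stop adversaries constructed below. Each of them evaluates the parties' programs $\mathrm{poly}(n,r)$ times.

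Sample all the random tapes, and let $\mathsf{out}$ be the outcome of the honest execution. For nonempty $U\subseteq[n]$ and $0\le i\le r$, let $Z_i^U$ be the output of $U$ when everyone outside $U$ is silent after round $i$. Then $Z_r^U=\mathsf{out}$, and $Z_0^U$ depends only on the tapes of $U$.

A *weight sequence* consists of random variables $w_1,\dots,w_r$ with $\sum_i|w_i|\le1$. It *avoids* a set $H$ of parties if each $w_i$ is an efficiently computable function of the values $Z_l^V$ with $l\le i$ and $V\cap H=\emptyset$.

A nonnegative weight sequence defines a randomized stopping time $\tau$. This is the first $i$ at which $w_1+\dots+w_i$ exceeds an independent uniform number in $[0,1]$, or $\infty$ if there is none. Given the tapes, $\tau=i$ has probability $w_i$.

**Claim 10.** *If $w$ avoids $\{h\}$, $h\in U$, and $\ell\in\{0,1\}$, then*
$$\Big|\mathbb E\sum_iw_i(Z^U_{i-\ell}-\mathsf{out})\Big|\le2\varepsilon.$$

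*Proof.* Suppose first that $w\ge0$, and corrupt everyone except $h$. By rushing, the adversary can compute $Z_i^V$ for any $V\not\ni h$ before it sends its messages of round $i$. So it can recognize $\tau$ in time to silence all parties outside $U$ after round $\tau-\ell$. This changes the expected output of $h$ by $\mathbb E\sum_iw_i(Z^U_{i-\ell}-\mathsf{out})$, which is therefore at most $\varepsilon$ in absolute value. For general $w$, treat its positive and negative parts separately. $\blacksquare$

Let $s=\lceil C\log r\rceil$ and $L=\lfloor n/(s+1)\rfloor-1$. Taking the constant in Theorem 2 large enough, we have $L\ge4$ and $L=\Omega(n/\log r)$.

Choose disjoint groups $G_0,\dots,G_L$ of $s+1$ parties each, with leaders $p_j\in G_j$. Let $\mathcal U_j$ be the family of the $2^s=\mathrm{poly}(r)$ subsets of $G_j$ that contain $p_j$. The *average defense* of group $j$ is
$$D_i^j=2^{-s}\sum_{U\in\mathcal U_j}Z_i^U.$$
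By averaging, Claim 10 holds with $D^0$ in place of $Z^U$ whenever $w$ avoids $G_0$.

**Lemma 11.** *Put $\delta=C(\varepsilon+e^{-s/1200})$, where $C\ge4$ is a suitable absolute constant. Let $k\in[L]$ and $\ell\in\{0,1\}$. Every nonnegative weight sequence $w$ that avoids $G_0\cup G_k$ satisfies*
$$\mathbb E\sum_iw_i\,|D^0_{i-\ell}-D^k_{i-\ell}|\le\delta.$$

Section 4.2.1 proves the lemma. We first deduce the theorem.

Let $X_i$ now denote the lower median of $D_i^1,\dots,D_i^L$, so that $X_r=\mathsf{out}$. We show that this sequence behaves enough like a martingale for a gap argument to apply. Put
$$\Lambda=(4r)^{4/L},\qquad\beta=\sqrt{\Lambda/r}.$$
Call round $i$ a *jump* if $|X_i-X_{i-1}|>\beta$. Let $\mathcal J$ be the event that some round is a jump.

**Step 1: Bounding the probability of a jump.** Let $N_i$ be the least number of indices one must delete from $[L]$ so that all remaining values $D^k_{i-1},D^k_i$ lie in one interval of length $\beta$. If $N_i<L/2$, both medians lie in that interval. So a jump forces $N_i\ge L/2$.

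Define
$$u_i=\Lambda^{N_i-L/2},\qquad I_i=1+u_1+\dots+u_i,\qquad w_i=\frac1{I_{i-1}}-\frac1{I_i}=\frac{u_i}{I_{i-1}I_i}.$$
Define $N_i^{(k)}$ like $N_i$, using the index set $[L]\setminus\{k\}$. Define $w^{(k)}$ by the same formulas with $N_i^{(k)}$ in place of $N_i$. Then $w^{(k)}$ is a nonnegative weight sequence that avoids $G_0\cup G_k$. Since $N_i-1\le N_i^{(k)}\le N_i$, we have $w_i\le\Lambda w_i^{(k)}$.

The weights $w_i^{(k)}\operatorname{sgn}(D_i^k-D_{i-1}^k)$ avoid $G_0$. By Claim 10, their expected sum against $D_i^0-D_{i-1}^0$ is at most $4\varepsilon\le\delta$. Two applications of Lemma 11 then give
$$\mathbb E\sum_iw_i^{(k)}|D_i^k-D_{i-1}^k|\le3\delta.$$
Let $E_i^k=|D_i^k-D_i^0|+|D_i^k-D_{i-1}^k|$. Using Lemma 11 once more, and $w_i\le\Lambda w_i^{(k)}$, we get
$$\mathbb E\sum_iw_iE_i^k\le4\Lambda\delta\qquad\text{for every }k\in[L].\tag7$$

On $\mathcal J$ we have $I_r\ge2$, so $\sum_iw_i\ge1/2$. The rounds with $N_i<L/4$ carry total weight at most $r\Lambda^{-L/4}=1/4$. In every other round, at least $L/4$ indices $k$ have $D^k_{i-1}$ or $D_i^k$ at distance more than $\beta/2$ from $D_i^0$. These indices satisfy $E_i^k>\beta/2$. Hence $\frac1L\sum_k\sum_iw_iE_i^k\ge\beta/32$ on $\mathcal J$, and (7) gives
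$$\Pr[\mathcal J]\le128\Lambda\delta/\beta.\tag8$$

**Step 2: Bounding the effect of small gaps.** Put $v_i=(X_i-X_{i-1})/(r\beta)$ if none of the rounds $1,\dots,i$ is a jump, and $v_i=0$ otherwise. These weights avoid $G_0$, and $|v_i|\le1/r$.

A median satisfies $|X_i-D_i^0|\le\frac2L\sum_k|D_i^k-D_i^0|$. Apply Claim 10 to $v$, and Lemma 11 to the constant weights $1/r$. For $\ell\in\{0,1\}$, this gives
$$\Big|\mathbb E\sum_iv_i(\mathsf{out}-X_{i-\ell})\Big|\le2\varepsilon+2\delta\le3\delta.$$

Now sum the identity
$$(\mathsf{out}-X_{i-1})^2-(\mathsf{out}-X_i)^2=(X_i-X_{i-1})\big[(\mathsf{out}-X_{i-1})+(\mathsf{out}-X_i)\big]$$
over the rounds before the first jump, or over all rounds if there is none. The final square is at most $1$ on $\mathcal J$ and is $0$ otherwise. Therefore
$$\mathbb E(\mathsf{out}-X_0)^2\le\Pr[\mathcal J]+6r\beta\delta.\tag9$$

**Step 3: The outcome is initially unknown.** Apply Claim 10 with $\ell=1$ to the weights $(1,0,\dots,0)$ and $(X_0,0,\dots,0)$. We get
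$$\mathbb ED_0^0\le\tfrac12+2\varepsilon,\qquad\mathbb E[X_0\,\mathsf{out}]\le\mathbb E[X_0D_0^0]+2\varepsilon.$$
The variables $X_0$ and $D_0^0$ depend on disjoint sets of tapes, so they are independent. With $\bar x=\mathbb EX_0$, it follows that
$$\mathbb E(\mathsf{out}-X_0)^2\ge\tfrac12-\bar x+\bar x^2-8\varepsilon\ge\tfrac14-2\delta.\tag{10}$$

**Conclusion.** Combining (8), (9), and (10) gives $\frac14\le136\,\delta\sqrt{r\Lambda}$. Since $L\ge4$, we have $\sqrt{r\Lambda}\le2r$. So, for a large enough constant in the definition of $s$, the term $Ce^{-s/1200}$ in $\delta$ is at most half of $1/(544\sqrt{r\Lambda})$. Hence
$$\varepsilon\ge\frac1{C\sqrt{r\Lambda}}=\frac{(4r)^{-2/L}}{C\sqrt r}.$$
Since $L=\Omega(n/\log r)$, Theorem 2 follows. $\blacksquare$

*Proof of Corollary 3.* Theorem 1 gives $\mathrm{opt}(n)=O(4^n)$. For the lower bound, take $r=\lfloor2^{n/(4C)}\rfloor$, where $C$ is the constant of Theorem 2. For large $n$, every $r$-round protocol has unfairness at least $r^{-3/4}/C$. So $\mathrm{opt}(n)\ge r^{1/4}/C=2^{\Omega(n)}$. $\blacksquare$

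#### 4.2.1 Averaging over Subsets: Proof of Lemma 11

A second-moment computation would only give an error of order $\sqrt\varepsilon$. To obtain order $\varepsilon$, we use an entropy-like potential whose scale shrinks as more sets are averaged.

**Lemma 12.** *Let $(a_S)_{S\subseteq[s]}$ be random variables in $[-1,1]$. For $0\le j\le s$ and $T\subseteq\{j+1,\dots,s\}$, let $a_{j,T}$ be the average of $a_{S\cup T}$ over $S\subseteq[j]$. Put $\theta=1/400$, $q_j=e^{\theta(s/3-j)}$, and $g_q(y)=y/(|y|+q)$. Suppose that $\alpha\ge0$, and that for all $j\in[s]$ and $T\subseteq\{j+1,\dots,s\}$,*
$$\mathbb E\big[g_{q_{j-1}}(a_{j-1,T})\cdot a_{j-1,T\cup\{j\}}\big]\le\alpha.$$
*Then $\mathbb E|a_{s,\emptyset}|\le25\alpha+601e^{-s/1200}$.*

*Proof.* For $q>0$, define
$$\phi_q(y)=(|y|+q)\ln(1+|y|/q)-|y|,\qquad\psi_q(y)=\frac{y^2}{|y|+q}.$$
Then $\phi_q''(y)=1/(|y|+q)$ and $0\le\phi_q(y)\le y^2/(2q)$. Also, $\psi_q(y)\ge|y|-q$.

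For reals $y,z$, let $M=\max\{|y|,|z|\}$. The formula for $\phi_q''$ gives
$$\Gamma:=\frac{\phi_q(y)+\phi_q(z)}2-\phi_q\Big(\frac{y+z}2\Big)\ge\frac{(y-z)^2}{8(M+q)}.$$
We claim that
$$\psi_q\Big(\frac{y+z}2\Big)\le\psi_q(M)\le96\,\Gamma+2g_q(y)z.\tag{11}$$
The first inequality holds because $\psi_q$ increases with $|y|$. For the second, there are two cases.

* If $|y-z|\le M/2$, then $yz\ge M^2/2$, so $2g_q(y)z\ge\psi_q(M)$.
* Otherwise, $96\Gamma\ge3\psi_q(M)$, while $g_q(y)z\ge-\psi_q(M)$.

Next we shrink the scale to $q'=qe^{-\theta}$. Since $\ln(1+u)\ge u/(1+u)$,
$$-q\,\partial_q\phi_q(y)=|y|-q\ln(1+|y|/q)\le\psi_q(y).$$
Moreover, $\psi_{\tilde q}\le2\psi_q$ for all $\tilde q\in[q',q]$. Therefore
$$\phi_{q'}+\theta\psi_{q'}\le\phi_q+4\theta\psi_q\le\phi_q+\psi_q/96.$$
Together with (11), this gives
$$(\phi_{q'}+\theta\psi_{q'})\Big(\frac{y+z}2\Big)\le\frac{\phi_q(y)+\phi_q(z)}2+\frac{g_q(y)z}{48}.\tag{12}$$

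Let $P_j$ and $Q_j$ be the averages over $T$ of $\mathbb E\phi_{q_j}(a_{j,T})$ and $\mathbb E\psi_{q_j}(a_{j,T})$, respectively. Apply (12) with $q=q_{j-1}$, $y=a_{j-1,T}$, and $z=a_{j-1,T\cup\{j\}}$, whose midpoint is $a_{j,T}$. We get $P_j+\theta Q_j\le P_{j-1}+\alpha/48$.

Put $\nu=e^{-s/1200}$. Then $P_0\le\nu/2$, and summing over $j$ gives
$$\theta\sum_{j=1}^sQ_j\le\frac\nu2+\frac{s\alpha}{48}.$$
At least $s/3$ indices $j$ satisfy $j\ge2s/3$. For these, $q_j\le\nu$, so $Q_j\ge\mathbb E|a_{s,\emptyset}|-\nu$ by the triangle inequality. Hence
$$\mathbb E|a_{s,\emptyset}|\le\nu+\frac{3\nu}{2\theta s}+\frac\alpha{16\theta}\le601\nu+25\alpha.\qquad\blacksquare$$

*Proof of Lemma 11.* Let $W_i$ be the average of $Z_i^{U\cup V}$ over $U\in\mathcal U_0$ and $V\in\mathcal U_k$. Identify $G_0\setminus\{p_0\}$ with $[s]$. For $S\subseteq[s]$, put
$$a_S(i)=Z_{i-\ell}^{\{p_0\}\cup S}-2^{-s}\sum_{V\in\mathcal U_k}Z_{i-\ell}^{\{p_0\}\cup S\cup V}.$$
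Let $\tau$ be the randomized stopping time of $w$. Set $a_S=a_S(\tau)$ if $\tau<\infty$, and $a_S=0$ otherwise.

We check the hypothesis of Lemma 12. Every set that occurs in $a_{j-1,T}(i)$ omits party $j$. Hence the weights $w_i\,g_{q_{j-1}}(a_{j-1,T}(i))$ avoid $\{j\}$. On the other hand, $a_{j-1,T\cup\{j\}}(i)$ is an average of differences $Z^U_{i-\ell}-Z^{U'}_{i-\ell}$ in which both $U$ and $U'$ contain $j$. So Claim 10 gives the hypothesis with $\alpha=4\varepsilon$.

Since $a_{s,\emptyset}(i)=D^0_{i-\ell}-W_{i-\ell}$, Lemma 12 yields
$$\mathbb E\sum_iw_i|D^0_{i-\ell}-W_{i-\ell}|\le100\varepsilon+601e^{-s/1200}.$$
Exchanging the roles of $G_0$ and $G_k$ gives the same bound for $D^k$. The triangle inequality completes the proof. $\blacksquare$

## A Technical Details for Theorem 1: Implementing the Dealer

Recall that $r\ge4^n$ in the nontrivial case, so the number of subsets is polynomial.

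**Finite Precision.** Put $b=\lambda+\lceil Cn\log r\rceil$ and $\omega_k=2^{-3bk}$. The finite dealer rounds the setup values down to multiples of $\omega_{n+1}$. In a call of $\mathsf{Toss}$ with $k$ parties, it rounds the new defenses down to multiples of $\omega_k$. Whenever it will round to multiples of $\omega_k$, it generates its Gaussian and uniform samples, and performs each operation, to accuracy $\omega_{k+1}$.

A *schedule* lists the aborted steps and the parties named in them. There are $r^{O(n)}$ schedules. Couple the finite and ideal dealers by using the same underlying samples, indexed by the history of the schedule. Each random choice in steps 2 and 3 of $\mathsf{Mask}$ is made by comparing a probability with an independent uniform sample.

Except with probability $r^{O(n)}2^{-b}\le2^{-\lambda}$, the ideal computation has the following properties for all schedules simultaneously.

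1. Every underlying standard Gaussian sample is at most $b$ in absolute value.
2. Every comparison with a uniform sample is decided by a margin of at least $2^{-b}$.
3. Every value to be rounded to a multiple of $\omega_k$ is at distance at least $2^{-b}\omega_k$ from all such multiples.

This is a union bound. For the third property, fix a schedule and apply the proof of Claim 9 to all subsets, with no observed channels. It shows inductively that each defense is a mixture of Gaussians of variance $1$. So each defense violates the property with probability $O(2^{-b})$.

Under property 1, all quantities have absolute value at most $b^{O(1)}r^{O(n)}$. As long as the comparisons agree, one call of $\mathsf{Toss}$ amplifies errors by a factor of at most $b^{O(1)}r^{O(n)}\le2^b$. Indeed, each $Y_i$ is a linear combination of $x_A$ and Gaussian samples. Every other quantity is obtained from these and the inputs by a constant number of sums, products, fixed scalings, and applications of the $1$-Lipschitz functions $|\cdot|$, $\tanh$, and $1/\cosh$.

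By induction along the execution, a call with $k$ parties has inputs accurate to within $\omega_{k+1}$. Its errors are then at most $2^b\omega_{k+1}=2^{-2b}\omega_k$. By properties 2 and 3, no comparison and no rounding changes. So the finite dealer shows exactly the rounded ideal defenses. It also produces the same outcome, because rounding down preserves the event $x\ge0$.

An adversary against the ideal dealer can do the rounding itself. Thus the bound of Section 4.1 holds for the finite dealer, up to $2^{-\lambda}$. All numbers have $O(nb)$ bits, so the finite dealer runs in polynomial time.

**Removing the Dealer.** Replace each step by one secure computation with identifiable abort among the active parties. The computation reconstructs what it needs from the outputs of the last successful call, and performs the dealer's step. It outputs

* a fresh XOR-sharing of each new defense $x_{U,i}$ among $U$, and
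* a fresh XOR-sharing of the dealer's private state among $A$.

The final step of $\mathsf{Toss}$ outputs the outcome instead.

Each call also generates a fresh signature key pair. It signs each party's bundle of shares together with that party's index, and gives everyone the verification key. Signatures exist because oblivious transfer implies one-way functions. The verification key of the last successful call is a public parameter of the next call. If some input is not validly signed, that call outputs only the name of the first offender, and the parties treat this as an abort.

By sequential composition, we may treat the calls as ideal. Except with negligible probability, the adversary forges no signature, so every successful call uses the correct shares. The dealer's state, and each defense of a set containing $h$, is hidden by the share of $h$. Hence the adversary's view can be simulated from the defenses of the sets $U\not\ni h$ and the values addressed to everyone.

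After $p$ aborts, the remaining parties still hold all shares of the previous defenses of all $U\subseteq A\setminus\{p\}$. These are exactly the inputs of the recursive call. A last remaining party holds its own defense in the clear. Finally, the honest parties agree on every abort, and so they agree on the outcome.

Thus every efficient malicious adversary is simulated, up to negligible error, by an adversary in the dealer model of Section 4.1. $\blacksquare$
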